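\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator*{\essinf}{ess\,inf}

\begin{document}

\title{\sc Harnack's inequality for anisotropic doubly nonlinear parabolic equations with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when the intrinsic Harnack inequality holds for anisotropic doubly nonlinear parabolic equations with bounded measurable coefficients. The class contains the anisotropic parabolic $p$-Laplace, porous medium and Trudinger equations. The inequality holds for every ellipticity constant if and only if the degrees of homogeneity $m_i(p_i-1)$ have a common supercritical value. For a fixed ellipticity constant it persists when the degrees are close to such a value. In particular, the Harnack inequality of Ciani, Mosconi and Vespri does not extend to general measurable coefficients as soon as two exponents differ. The positive results rest on measure theoretic De Giorgi type lemmas and do not use continuity of solutions.
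\medskip

\noindent Key words: Anisotropic diffusion, doubly nonlinear parabolic equation, intrinsic Harnack inequality, De Giorgi's method, convex integration.
\medskip

\noindent\textit{2020 Mathematics Subject Classification:} 35K59, 35K65, 35K67, 35B45, 35B65.
\end{abstract}

\section{Introduction}

The subject of this article is Harnack's inequality for nonnegative weak solutions of
\begin{equation}\label{model}
\partial_tu=\sum_{i=1}^N\partial_i\bigl(a_i(x,t)|\partial_iu^{m_i}|^{p_i-2}\partial_iu^{m_i}\bigr),
\qquad N\ge2,\quad p_i>1,\quad m_i>0,
\end{equation}
where the coefficients are measurable and $\Lambda^{-1}\le a_i\le\Lambda$. For $m_i=1$ this is the anisotropic parabolic $p$-Laplace equation, and for $p_i=2$ the anisotropic porous medium equation. We write
\[
\lambda_i=m_i(p_i-1),\qquad \sigma=\sum_{i=1}^N\frac1{p_i},\qquad
E=\sum_{i=1}^Nu^{\lambda_i}|\partial_i\log u|^{p_i}.
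\]
More generally, we consider equations $\partial_tu=\dv J$ in which the flux vanishes on $\{u=0\}$ and satisfies
\begin{equation}\label{structure}
J\cdot\nabla\log u\ge L^{-1}E,\qquad |J_i|\le L\,u^{\lambda_i/p_i}E^{1-1/p_i}
\quad\text{a.e. on }\{u>0\}
\end{equation}
for some $L\ge1$. These are the structure conditions of Ciani, Henriques, Savchenko and Skrypnik \cite{CHSS} in a different notation. Equation \eqref{model} satisfies them with $L$ depending on $\Lambda$ and the exponents.

Our main result, Theorem \ref{thm1}, states that the intrinsic Harnack inequality holds for every ellipticity constant precisely when
\begin{equation}\label{cond}
\lambda_1=\dots=\lambda_N=\lambda\qquad\text{and}\qquad(1-\lambda)\sigma<1.
\end{equation}
There is no restriction on the spread of the $p_i$. For given $L$, the inequality remains true when the $\lambda_i$ are close to such a $\lambda$, see Theorem \ref{thm2}. On the other hand, as soon as two of the $\lambda_i$ differ, there is a smooth positive solution on all of $\R^{N+1}$ for which $u(0,t_0)/u(0,t_1)$, $t_0<t_1$, is unbounded, see Theorem \ref{thm3}. Thus the failure cannot be repaired by another choice of intrinsic cylinders or waiting time.

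We apply De Giorgi type lemmas which turn information on the measure of a level set into a pointwise bound. Liao \cite{Liao} and Banerjee, Garain and Kinnunen \cite{BGK} used such lemmas, including a version with initial data, to assign pointwise values to supersolutions through semicontinuous regularization, with no appeal to continuity. We treat pointwise values in the same way. The main new step is Lemma \ref{descent}, which moves information from a high level to a lower one at nearly the rate given by conservation of mass. It works for slow and fast diffusion alike, and thanks to it the expansion of positivity is needed only once. The counterexample is built from its level lines, which are rounded wedges whose shape depends on the level.

In the isotropic case, Harnack's inequality with measurable coefficients is due to Moser \cite{Moser} for linear equations, to Trudinger \cite{Trudinger} for $\lambda=1$, and to DiBenedetto, Gianazza and Vespri \cite{DGV1,DGV2} for equations of $p$-Laplace and porous medium type. For doubly nonlinear equations see \cite{BHSS,BDGLS}.

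In the anisotropic case, Ciani, Mosconi and Vespri \cite{CMV} proved an intrinsic Harnack inequality for \eqref{model} with $a_i=m_i=1$, when $2<p_i<(N+1)/\sigma$ and $\sigma>1$. Their proof uses translation invariance and comparison with Barenblatt solutions. For measurable coefficients, expansion of positivity was obtained in \cite{CHSS} when the $\lambda_i$ are close to each other. Harnack's inequality is known for the anisotropic Trudinger equation, where all $\lambda_i=1$, see Ciani, Galeotti and Skrypnik \cite{CGS} and the references therein. Byun and Kim \cite{BK} treat elliptic equations in nondivergence form. To our knowledge, the remaining cases of the parabolic problem with measurable coefficients were open. We work with locally bounded solutions, and we do not try to find the largest admissible gap between the $\lambda_i$ for a given $L$.

Section 2 contains the definitions, the tools that we quote and the main results. Energy estimates are derived in Section 3. In Section 4 we prove the De Giorgi type lemmas and the Harnack inequality, and in Section 5 we construct the counterexamples.

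\section{Preliminaries and main results}

Let $p=\min p_i$, $q=\max p_i$, $p_i'=p_i/(p_i-1)$ and $D_r=(-r,r)^N$. We abbreviate $u(\cdot,t)$ to $u(t)$. The intrinsic boxes and cylinders are
\[
K(k,\tau)=\bigl\{x:|x_i|<(\tau k^{\lambda_i-1})^{1/p_i},\ i=1,\dots,N\bigr\},\qquad
Q(k,\tau)=K(k,\tau)\times(-\tau,\tau),
\]
and $K_R=K(1,R)$.

\begin{Definition}\label{class}
Let $\mathcal U\subset\R^{N+1}$ be open. Let $u\ge0$ be locally bounded in $\mathcal U$ and continuous in time with values in $L^1_{\loc}$, and let $\partial_i\max\{u,k\}\in L^{p_i}_{\loc}$ for all $i$ and all $k>0$. We write $u\in\cS^+(L)$ if
\[
\partial_tu=\dv J+S
\]
in distributions, where $0\le S\in L^\infty_{\loc}$, $J_i\in L^{p_i'}_{\loc}$, $J=0$ a.e. on $\{u=0\}$ and \eqref{structure} holds. If $S=0$, we write $u\in\cS(L)$. If moreover $J$ is the flux in \eqref{model}, we call $u$ a weak solution of \eqref{model}.
\end{Definition}

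Locally bounded weak solutions in the sense of \cite{CHSS} belong to some $\cS(L)$. Membership of a class on a closed set means membership in a neighborhood of that set. The semicontinuous regularizations of $u$ are
\[
u_*(z)=\lim_{r\to0}\essinf_{B_r(z)}u,\qquad u^*(z)=\lim_{r\to0}\esssup_{B_r(z)}u.
\]
They satisfy $u_*\le u\le u^*$ almost everywhere.

\begin{Lemma}\label{scaling}
Let $u\in\cS^+(L)$.
\begin{itemize}
\item[(a)] Let $k,\tau,r_i>0$ and $B^{-1}\le\tau k^{\lambda_i-1}r_i^{-p_i}\le B$ for all $i$. Then
\[
v(x,t)=k^{-1}u\bigl(x_0+(r_1x_1,\dots,r_Nx_N),t_0+\tau t\bigr)
\]
belongs to $\cS^+(BL)$, and to $\cS(BL)$ if $u\in\cS(L)$. When $B=1$, we call $v$ the $(k,\tau)$-rescaling of $u$.
\item[(b)] Let $\lambda>0$, and let $\kappa(t)>0$ be a nonincreasing $C^1$ function with $\frac12\le\kappa^{\lambda_i-\lambda}\le2$ for all $i$. Then $w=u/\kappa$, as a function of $x$ and $\tau=\int\kappa^{\lambda-1}dt$, belongs to $\cS^+(2L)$.
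\end{itemize}
\end{Lemma}

\begin{proof}
In (a) the new flux is $\tau J_i/(kr_i)$, and $E(v)$ is within a factor $B$ of $(\tau/k)E(u)$. In (b) the new flux is $\kappa^{-\lambda}J$, the new source is $\kappa^{-\lambda}(S+|\kappa'|w)$, and $E(w)$ is within a factor $2$ of $\kappa^{-\lambda}E(u)$. Substitution in \eqref{structure} gives both claims.
\end{proof}

The next two facts are classical, see \cite[Chapter I]{DiB}.

\begin{Lemma}\label{tools}
(a) If $v\in W^{1,1}(D_1)$ and $k<l$, then
\[
(l-k)\,|\{v\le k\}|\,|\{v\ge l\}|\le C(N)\int_{\{k<v<l\}}|\nabla v|\,dx.
\]
(b) If $0\le Y_{j+1}\le CB^jY_j^{1+1/N}$ with $B>1$, and $Y_0\le C^{-N}B^{-N^2}$, then $Y_j\to0$.
\end{Lemma}

The lamination hull of a set of matrices consists of all matrices obtained from it in finitely many steps, each step being a convex combination of two matrices whose difference has rank at most one. We need a special case of a theorem of M\"uller and \v Sver\'ak \cite[Theorem 3.1]{MS}.

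\begin{Theorem}\label{ci}
Let $\mathcal M\subset\R^{2\times3}$ be a bounded open set whose lamination hull contains $0$. For every cube in $\R^3$ and every $\epsilon>0$ there is a Lipschitz map $w$ from the cube to $\R^2$, vanishing on the boundary, with $|w|\le\epsilon$ and $Dw\in\mathcal M$ a.e.
\end{Theorem}

\begin{Definition}
A class of solutions satisfies the intrinsic Harnack inequality if there is $C>1$ with the following property. Whenever $u$ belongs to the class in $\mathcal U$, $z_0=(x_0,t_0)$, $k,\tau>0$ and $z_0+Q(k,C\tau)\subset\mathcal U$, we have
\begin{equation}\label{H}
u^*(z_0)\ge k\quad\Longrightarrow\quad u_*(x,t_0+\tau)\ge k/C\quad\text{for every }x\in x_0+K(k,\tau/C).
\end{equation}
\end{Definition}

For continuous $u$ and $k=u(z_0)$ this is the usual forward inequality. The backward inequality follows by contraposition: if $u_*(z_0)<k$ and $z_0+Q(Ck,2^qC\tau)\subset\mathcal U$, then $u^*(x,t_0-\tau)<Ck$ for $x\in x_0+K(Ck,\tau/C)$.

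Our main result is the following characterization.

\begin{Theorem}\label{thm1}
Let $N\ge2$, $p_i>1$ and $m_i>0$. The following are equivalent.
\begin{itemize}
\item[(i)] Condition \eqref{cond} holds.
\item[(ii)] For every $L$, the class $\cS(L)$ satisfies the intrinsic Harnack inequality.
\item[(iii)] For every $\Lambda$, the class of weak solutions of \eqref{model} with measurable coefficients $\Lambda^{-1}\le a_i\le\Lambda$ satisfies the intrinsic Harnack inequality.
\end{itemize}
\end{Theorem}

\begin{Corollary}
For the anisotropic parabolic $p$-Laplace equation, (iii) holds if and only if $p_1=\dots=p_N>\frac{2N}{N+1}$. For the anisotropic porous medium equation, it holds if and only if $m_1=\dots=m_N>\frac{N-2}{N}$.
\end{Corollary}

Theorem \ref{thm1} follows from two more precise statements.

\begin{Theorem}\label{thm2}
Let $\lambda>0$, $(1-\lambda)\sigma<1$ and $L\ge1$. There are $\epsilon_*>0$ and $C>1$, depending only on $N$, $p_i$, $\lambda$ and $L$, such that $\cS(L)$ satisfies \eqref{H} whenever $\max_i|\lambda_i-\lambda|\le\epsilon_*$.
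\end{Theorem}

\begin{Theorem}\label{thm3}
Assume that \eqref{cond} fails. There are $L$ and $\Lambda$, depending only on the exponents, and a continuous $u\in\cS(L)$ in $\R^{N+1}$ with the following properties.
\begin{itemize}
\item[(a)] For every $C$ there are $t_0<t_1$ with $u(0,t_0)>Cu(0,t_1)$.
\item[(b)] On every bounded cylinder, $u$ is a uniform limit of continuous weak solutions of equations \eqref{model} with $\Lambda^{-1}\le a_i\le\Lambda$.
\end{itemize}
If the $\lambda_i$ are not all equal, then $u$ is smooth and positive and depends on only two space variables.
\end{Theorem}

\section{The energy estimates}

In Sections 3 and 4 we fix $\lambda>0$ with $(1-\lambda)\sigma<1$. Choose $\vartheta$ and $\beta$ with
\[
0<\vartheta<\min\{1,\lambda\},\quad(1-\vartheta)\sigma<1,\qquad
\beta>\max\{0,\lambda-1\},\quad(\beta+1-\lambda)\sigma<1.
\]
Fix $n\ge q/(1-\vartheta)$, and then $\epsilon_0,\gamma>0$ so small that
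\[
\lambda-\epsilon_0-\gamma(q-1)\ge\vartheta,\qquad\beta+1-\lambda-\epsilon_0>0,\qquad(\beta+1-\lambda+\epsilon_0)\sigma<1.
\]
We assume that $\epsilon:=\max_i|\lambda_i-\lambda|\le\epsilon_0$. The numbers
\begin{equation}\label{beta}
\beta_i=\frac{\beta+1-\lambda_i}{p_i}\qquad\text{and}\qquad d=\sum_i\beta_i
\end{equation}
are then bounded away from $0$, and $d<1$ is bounded away from $1$. We call $N,p_i,\lambda,L$ the data. Constants $c,C>0$ depend only on the data, and on a parameter $\alpha$ if one is present. In particular, they are uniform in the $\lambda_i$.

For $k>0$, let
\[
f_k(v)=\bigl(1-(v/k)^\gamma\bigr)_+,\qquad F_k(v)=\int_0^vf_k,\qquad G_k(v)=F_k(k)-F_k(v).
\]
Then $c\min\{v,k\}\le F_k(v)\le\min\{v,k\}$ and $0\le G_k\le k$.

\begin{Lemma}\label{energy}
Let $0\le\zeta\le1$ be Lipschitz and compactly supported in space. If $u\in\cS^+(L)$ and $k>0$, then
\begin{multline}\label{e1}
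\int G_k(u)\zeta^n\,dx\Big|_{t_1}^{t_2}+c\iint_{\{0<u<k\}}(u/k)^\gamma E\zeta^n\\
\le\iint G_k(u)\partial_t\zeta^n+C\sum_ik^{\lambda_i}\iint_{\{u<k\}}(u/k)^\vartheta\zeta^{n-q}|\partial_i\zeta|^{p_i}.
\end{multline}
If $u\in\cS(L)$, $u\le2$ and $\frac12\le k\le1$, then
\begin{equation}\label{e2}
\int(u-k)_+^2\zeta^n\,dx\Big|_{t_1}^{t_2}+c\iint_{\{u>k\}}E\zeta^n
\le C\iint_{\{u>k\}}\Bigl(|\partial_t\zeta|+\sum_i|\partial_i\zeta|^{p_i}\Bigr).
\end{equation}
Double integrals are taken over $t_1<t<t_2$.
\end{Lemma}

\begin{proof}
Let $f$ be monotone, Lipschitz and constant near $0$, and let $F'=f$. Then
\begin{equation}\label{chain}
\int F(u)\zeta^n\,dx\Big|_{t_1}^{t_2}=\iint\Bigl(F(u)\partial_t\zeta^n-J\cdot\nabla\bigl(f(u)\zeta^n\bigr)+Sf(u)\zeta^n\Bigr).
\end{equation}
This is the chain rule of Alt and Luckhaus \cite{AL}. To obtain it, multiply the forward and the backward Steklov averages of the equation by $f(u)\zeta^n$. Since $F(b)-F(a)$ lies between $f(a)(b-a)$ and $f(b)(b-a)$, the two limits give the two opposite inequalities.

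Take $f(v)=f_k(\max\{v,\delta\})$. The term containing $S$ is nonnegative. On $\{\delta<u<k\}$, conditions \eqref{structure} and Young's inequality give
\begin{align*}
-J\cdot\nabla f(u)&\ge\gamma L^{-1}(u/k)^\gamma E,\\
|J_i||\partial_i\zeta^n|&\le\frac{\gamma}{2NL}(u/k)^\gamma E\zeta^n+Ck^{\lambda_i}(u/k)^{\lambda_i-\gamma(p_i-1)}\zeta^{n-p_i}|\partial_i\zeta|^{p_i},
\end{align*}
where $\lambda_i-\gamma(p_i-1)\ge\vartheta$. The integral of $|J||\nabla\zeta^n|$ over $\{u\le\delta\}$ tends to zero with $\delta$, because $J=0$ on $\{u=0\}$. Letting $\delta\to0$ proves \eqref{e1}. The choice $f(v)=2(v-k)_+$ gives \eqref{e2} in the same way.
\end{proof}

The next lemma shows that little mass escapes from a large box. For $R\ge1$, let $\zeta_R(x)$ be a cutoff function which equals $1$ on $K_R$, is supported in $K_{2R}$ and satisfies $|\partial_i\zeta_R|\le CR^{-1/p_i}$.

\begin{Lemma}\label{mass}
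Let $u\in\cS^+(L)$ on $\overline K_{2R}\times[t_1,t_2]$ and $y(t)=\int F_1(u(t))\zeta_R^n\,dx$. Then
\begin{align}
y(t_2)-y(t_1)&\ge c\iint_{\{0<u<1\}}u^\gamma E\zeta_R^n-\omega(R)\int_{t_1}^{t_2}y^\vartheta\,dt,\label{m1}\\
y(t_2)&\ge\min\{y(t_1),1\}-\omega(R)(t_2-t_1),\label{m2}
\end{align}
where $\omega(R)=CR^{(1-\vartheta)\sigma-1}\to0$ as $R\to\infty$.
\end{Lemma}

\begin{proof}
Apply \eqref{e1} with $k=1$. Since $n-q\ge n\vartheta$, the error term at time $t$ is at most
\[
CR^{-1}\int_{K_{2R}}\bigl(F_1(u)\zeta_R^n\bigr)^\vartheta dx\le CR^{-1}|K_{2R}|^{1-\vartheta}y(t)^\vartheta.
\]
This proves \eqref{m1}. If $y(t_2)<\min\{y(t_1),1\}$, apply \eqref{m1} from the last time at which the continuous function $y$ equals this minimum. This gives \eqref{m2}.
\end{proof}

\section{Proof of the Harnack inequality}

We start with three De Giorgi type lemmas. Statements of this kind are found in \cite{DGV2,Liao,BGK}, and for the present class in \cite{CHSS}. We include a short proof in our normalization.

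\begin{Lemma}\label{DG}
Let $Q=D_1\times(-1,1)$ and $Q'=D_{1/2}\times(-\frac12,1)$. There is $\nu\in(0,1)$, depending only on the data, such that the following hold.
\begin{itemize}
\item[(a)] If $u\in\cS(L)$ and $u\le2$ in $Q$, and $|\{u>\frac12\}\cap Q|\le\nu$, then $u\le\frac34$ a.e. in $Q'$.
\item[(b)] If $u\in\cS^+(L)$ in $Q$ and $|\{u<1\}\cap Q|\le\nu$, then $u\ge\frac12$ a.e. in $Q'$.
\item[(c)] If $u\in\cS^+(L)$ on $\overline D_{1/2}\times[0,\nu]$ and $u(0)\ge1$ a.e. in $D_{1/2}$, then $u\ge\frac12$ a.e. in $D_{1/4}\times(0,\nu)$.
\end{itemize}
\end{Lemma}

\begin{proof}
For (b), let
\[
k_j=\tfrac12+2^{-j-1},\qquad Q_j=D_{k_j}\times(-k_j,1),\qquad A_j=\{u<k_j\}\cap Q_j.
\]
Let $\zeta_j$ equal $1$ on $Q_{j+1}$, vanish near the parabolic boundary of $Q_j$ and have Lipschitz constant at most $C2^j$. Put
\[
v_j=\min\{(k_j-u)_+,k_j-k_{j+1}\}\,\zeta_j^n.
\]
We have $G_{k_j}(u)\ge c4^{-j}$ where $u<k_{j+1}$, and $|\nabla u|\le C(1+E)$ where $\frac12\le u\le2$. Hence \eqref{e1} implies
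\[
\sup_t|A_{j+1}(t)|+\iint|\nabla v_j|\le CB^j|A_j|,
\]
where $A_{j+1}(t)$ is the time slice and $B>1$ depends on $q$. By Sobolev's inequality,
\[
2^{-j-2}|A_{j+1}(t)|^{1-1/N}\le C\int|\nabla v_j(t)|\,dx.
\]
Multiplying by $|A_{j+1}(t)|^{1/N}$ and integrating in time, we get $|A_{j+1}|\le CB^j|A_j|^{1+1/N}$ with a larger $B$. Lemma \ref{tools}(b) gives the claim.

For (a), use \eqref{e2}, the levels $l_j=\frac34-2^{-j-2}$, the sets $A_j=\{u>l_j\}\cap Q_j$ and $v_j=\min\{(u-l_j)_+,l_{j+1}-l_j\}\zeta_j^n$. For (c), repeat the proof of (b) with $Q_j=D_{k_j/2}\times(0,\nu)$ and time independent cutoff functions. The initial term in \eqref{e1} vanishes, the constants do not depend on $\nu$, and $|A_0|\le\nu$.
\end{proof}

The next two lemmas give an expansion of positivity. They follow the ideas of \cite{DGV1,DGV2}, which were adapted to anisotropic equations in \cite{CHSS}. We need a version that includes $\lambda=1$ and is uniform in the $\lambda_i$.

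\begin{Lemma}\label{shrink}
Let $\alpha\in(0,1)$. There is $\eta\in(0,1)$ with the following property. Let $\Theta=2\max\{1,\eta^{1-\lambda}\}$ and $\eta^{-\epsilon}\le2$. If $u\in\cS^+(L)$ on $\overline D_2\times[0,\Theta]$ and
\[
|\{u(t)>1\}\cap D_1|\ge\alpha\quad\text{for all }t\in[0,\Theta],
\]
then $u\ge\eta/2$ a.e. in $D_{1/2}\times I$, where $I$ is a neighborhood of some $t_0\in(0,\Theta)$. If $\lambda\ge1$, we may take $t_0=\Theta/2$.
\end{Lemma}

\begin{proof}
Let $\eta=2^{-M}$ and $\mathcal C=D_1\times(0,\Theta)$. For $k=2^{-j}$, $0\le j<M$, put $B_j=\{k/2<u<k\}\cap\mathcal C$. For these levels $k\le\Theta k^\lambda$ and $\frac12\le k^{\lambda_i-\lambda}\le2$. Thus \eqref{e1}, with a time independent cutoff function, gives $\iint_{B_j}E\le C\Theta k^\lambda$. Consequently
\[
\iint_{B_j}|\nabla u/k|^p\le C\Theta.
\]
Lemma \ref{tools}(a) and H\"older's inequality yield
\[
Y:=\Theta^{-1}|\{u<\eta\}\cap\mathcal C|\le C\Theta^{-1}\iint_{B_j}|\nabla u/k|\le C\bigl(|B_j|/\Theta\bigr)^{1-1/p}.
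\]
The sets $B_j$ are disjoint, so $Y\le CM^{1/p-1}$. Choose $M$ so large that $4Y\le\nu$, with $\nu$ from Lemma \ref{DG} for the constant $2L$.

The interval $(0,\Theta)$ contains at least $\Theta/(4\eta^{1-\lambda})$ disjoint intervals of length $2\eta^{1-\lambda}$. If $\lambda\ge1$, it is itself such an interval. For one of them, with midpoint $t_0$, the function $v=\eta^{-1}u(x,t_0+\eta^{1-\lambda}t)$ satisfies $|\{v<1\}\cap Q|\le4Y$. Since $v\in\cS^+(2L)$ by Lemma \ref{scaling}(a), Lemma \ref{DG}(b) applies.
\end{proof}

\begin{Lemma}\label{expansion}
Let $\alpha\in(0,1)$. There are $\eta_1,\epsilon_1>0$, $T_2\ge2$ and $T_1\in(0,T_2)$ with the following property. If $\epsilon\le\epsilon_1$, $u\in\cS^+(L)$ on $\overline D_2\times[0,T_2]$ and
\[
|\{u(t)>1\}\cap D_{1/2}|\ge\alpha\quad\text{for all }t\in[0,2],
\]
then $u_*\ge\eta_1$ on $D_{1/4}\times\{T_1\}$.
\end{Lemma}

\begin{proof}
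For $\lambda=1$ this is contained in Lemma \ref{shrink}.

\noindent\textbf{The case $\lambda>1$:} Let $v\in\cS^+(2L)$ and $|\{v(0)>1\}\cap D_{1/2}|\ge\alpha$. By \eqref{e1} with $k=1$, we have $\int_{D_1}F_1(v(t))\,dx\ge F_1(1)\alpha-Ct$. Hence there is $c_0\in(0,1)$ such that
\[
|\{v(t)>c_0\}\cap D_1|\ge c_0\quad\text{for }0\le t\le c_0.
\]
Given $t\ge0$, apply this to $v=k^{-1}u(x,k^{1-\lambda}\,\cdot\,)$ with $k=(1+t/c_0)^{-1/(\lambda-1)}$. Since $k^{\lambda-1}t\le c_0$, we obtain
\[
|\{u(t)>\kappa(t)\}\cap D_1|\ge c_0,\qquad\kappa(t)=c_0(1+t/c_0)^{-1/(\lambda-1)},
\]
as long as $\kappa(t)^{-\epsilon}\le2$.

Let $\eta$ and $\Theta$ be given by Lemma \ref{shrink} for $c_0$ and $2L$. The function $\tau(t)=\int_0^t\kappa^{\lambda-1}$ is unbounded and $\tau(t)\le t$. Define $T_1$ and $T_2$ by $\tau(T_1)=\Theta/2$ and $\tau(T_2)=\Theta$, and choose $\epsilon_1$ with $(\eta\kappa(T_2))^{-\epsilon_1}\le2$. By Lemma \ref{scaling}(b), Lemma \ref{shrink} applies to $u/\kappa$ in the variables $(x,\tau)$. The claim follows with $\eta_1=\eta\kappa(T_1)/2$.

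\noindent\textbf{The case $\lambda<1$:} Let $\eta$ be given by Lemma \ref{shrink} for $\alpha$ and $2L$, and $\nu$ by Lemma \ref{DG} for $2L$. Put
\[
A=2\nu^{-1}(2/\eta)^{1-\lambda},\qquad\eta_1=\tfrac14\eta\,e^{-2A/(1-\lambda)},
\]
and choose $\epsilon_1$ with $\eta_1^{-\epsilon_1}\le2$. For $1-1/A\le t<1$, let
\[
\kappa(t)=\bigl(A(1-t)\bigr)^{1/(1-\lambda)},\qquad\tau=\int_{1-1/A}^t\kappa^{\lambda-1},\qquad\text{so that}\quad\kappa=e^{-A\tau/(1-\lambda)}.
\]
Since $\kappa\le1$, Lemma \ref{shrink} applies to $u/\kappa$ for $0\le\tau\le2$. By continuity in time, there is $t_0\in(0,1)$ such that
\[
u(t_0)\ge k:=\eta\kappa(t_0)/2\ge2\eta_1\quad\text{a.e. in }D_{1/2}.
\]
The choice of $A$ gives $\nu k^{1-\lambda}=2(1-t_0)$. Lemma \ref{DG}(c), applied to $k^{-1}u(x,t_0+k^{1-\lambda}t)$, shows that $u\ge\eta_1$ a.e. in $D_{1/4}\times(t_0,2-t_0)$. We take $T_1=1$ and $T_2=2$.
\end{proof}

We now prove the lemma that lowers the level. Recall \eqref{beta}, and fix $\ell_0\in(0,\frac12]$, depending only on the data, with $\ell_0^{-\beta_i}\ge2$ for all $i$.

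\begin{Lemma}\label{descent}
Let $\alpha\in(0,1)$. There are $R,T\ge1$ with the following property. If $u\in\cS^+(L)$ on $\overline K_{2R}\times[0,T]$ and $|\{u(0)>\frac12\}\cap K_R|\ge\alpha$, then
\[
|\{u(t)>\ell/2\}\cap K_{2R}|\ge\alpha\ell^{-d}
\]
for some $t\in[0,T]$ and some $\ell\in(0,\ell_0]$.
\end{Lemma}

\begin{proof}
The constants in this proof do not depend on $R$ or $T$. Suppose that the conclusion fails. Since $d<1$, for all $t\in[0,T]$ and $\ell\in(0,1]$ we then have
\begin{equation}\label{d1}
|\{u(t)>\ell\}\cap K_{2R}|\le C\ell^{-d},\qquad\int_{K_{2R}}\min\{u(t),\ell\}\,dx\le C\ell^{1-d}.
\end{equation}
Let $y$ be as in Lemma \ref{mass}. Then $y\le C$ and $y(0)\ge2c_1$, where $c_1=\alpha F_1(\frac12)/2$. Assume that $\omega(R)T\le c_1$. By \eqref{m2} and \eqref{m1},
\begin{equation}\label{d2}
y\ge c_1\ \text{ on }[0,T],\qquad\iint_{\{0<u<1\}}u^\gamma E\zeta_R^n\le C.
\end{equation}

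Fix $\ell_1\in(0,1)$ so small that the last bound in \eqref{d1} is at most $c_1/2$ for $\ell=\ell_1$. Since $F_1(u)\le\min\{u,1\}$, it follows that $\int_{\{u(t)>\ell_1\}}\zeta_R^n\,dx\ge c_1/2$. For fixed $t$, let
\[
v=\bigl(\min\{u,\ell_1\}-\ell_1/2\bigr)_+\zeta_R^n,\qquad B=\{\ell_1/2<u<\ell_1\}\cap K_{2R}.
\]
By \eqref{d1}, the set $\{u>\ell_1/2\}\cap K_{2R}$, which contains $B$ and $\{v>0\}$, has measure at most $C$. The inequalities of H\"older and Sobolev give, for almost every $t$,
\[
\frac{c_1\ell_1}4\le\int v\,dx\le C\int|\nabla v|\,dx\le C\int_B|\nabla u|\zeta_R^n\,dx+CR^{-1/q}.
\]
For large $R$ the last term can be absorbed. On $B$ we have $|\nabla u|\le\delta+C_\delta u^\gamma E$ for every $\delta>0$. Since $|B|\le C$, a small fixed $\delta$ gives $\int_Bu^\gamma E\zeta_R^n\,dx\ge c$. Now \eqref{d2} implies $cT\le C$. We reach a contradiction by choosing first $T$ and then $R$ large enough.
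\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Assume first that $u^*(0,0)\ge1$ and $u\in\cS(L)$ in $Q(1,C_*)$. All sets used below lie in a bounded cylinder determined by the data, and $C_*$ is chosen so that $Q(1,C_*)$ contains its closure.

\noindent\textbf{Step 1: From a point value to measure.} We select a point as in Krylov and Safonov \cite{KS}. Let $V_k=Q(k,k^{-\beta})$. Its spatial half-sides are $k^{-\beta_i}$. Put $z_0=(0,0)$ and $k_0=u^*(z_0)$. If $u^*\le2k_j$ in $z_j+V_{k_j}$, we stop. Otherwise we choose $z_{j+1}\in z_j+V_{k_j}$ with $k_{j+1}:=u^*(z_{j+1})>2k_j$. Since $k_j\ge2^j$, all these cylinders stay in a fixed compact set. There $u$ is bounded, so the process stops at some point $(\bar x,\bar t)$ and some level $\bar k\ge1$.

The $(\bar k,\bar k^{-\beta})$-rescaling $v$ of $u$ at this point satisfies $v\le2$ in $Q$ and $v^*(0,0)=1$. By Lemma \ref{DG}(a), $|\{v>\frac12\}\cap Q|>\nu$. Hence $|\{v(t)>\frac12\}\cap D_1|\ge\alpha:=\nu/2$ for some $t\in(-1,1)$.

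\noindent\textbf{Step 2: Descent to a level of order one.} Let $R$ and $T$ be given by Lemma \ref{descent} for this $\alpha$. Call a pair $(k,t)$ good if
\[
\bigl|\{u(t)>k/2\}\cap\bigl(\bar x+K(k,Rk^{-\beta})\bigr)\bigr|\ge\alpha k^{-d}.
\]
Step 1 provides a good pair with $k=\bar k$ and $|t|\le C$.

Let $(k,t)$ be good and $k\ge1$. Apply Lemma \ref{descent} to the $(k,k^{-\beta})$-rescaling of $u$ at $(\bar x,t)$. We find $\ell\le\ell_0$ and $t'\in[t,t+Tk^{-\beta}]$ such that
\[
\bigl|\{u(t')>\ell k/2\}\cap\bigl(\bar x+K(k,2Rk^{-\beta})\bigr)\bigr|\ge\alpha(\ell k)^{-d}.
\]
Since $\ell^{-\beta_i}\ge2$, we have $K(k,2Rk^{-\beta})\subset K(\ell k,R(\ell k)^{-\beta})$. Thus $(\ell k,t')$ is good. Moreover $\alpha\ell^{-d}\le|K_{2R}|$, so that $\ell\ge c$.

We repeat this until the level drops below $1$. The time increments add up to at most $T\sum_{j\ge0}2^{-j\beta}$, and the last level lies in $[c,1)$. Consequently there are $T_0\ge1$ and $t_1\in[-T_0,T_0]$ with
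\[
|\{u(t_1)>c\}\cap K_C|\ge c.
\]

\noindent\textbf{Step 3: Expansion of positivity.} Apply \eqref{m2} with a large radius $R'$, depending only on the data. We get $y(t)\ge c$ for $T_0\le t\le T_0+2$. Since $y(t)\le\delta|K_{2R'}|+|\{u(t)>\delta\}\cap K_{2R'}|$ for every $\delta>0$, there are $c_*\in(0,1)$ and $\rho\ge4$ such that
\[
|\{u(t)>c_*\}\cap D_{\rho/2}|\ge c_*\quad\text{for all }t\in[T_0,T_0+2].
\]
By Lemma \ref{scaling}(a), the function $c_*^{-1}u(\rho x,T_0+t)$ belongs to $\cS(L')$, with $L'$ depending only on the data. We apply Lemma \ref{expansion} with $L'$ and $c_*\rho^{-N}$ in place of $L$ and $\alpha$. If $\epsilon\le\epsilon_*:=\min\{\epsilon_0,\epsilon_1\}$, we conclude that
\[
u_*\ge c_*\eta_1\quad\text{on }D_1\times\{T_3\},\qquad T_3=T_0+T_1\ge1.
\]

In the general case we apply this to the $(k,\tau/T_3)$-rescaling of $u$ at $z_0$. This proves \eqref{H} with $C=\max\{C_*,T_3,(c_*\eta_1)^{-1}\}$.
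\end{proof}

\section{Proof of the negative results}

The auxiliary symbols of Sections 3 and 4 are not used again. We write $A\approx B$ if the ratio $A/B$ lies between positive constants that depend only on the exponents.

\begin{Lemma}\label{example}
Let $N=2$ and $\lambda_1\ne\lambda_2$. There are a smooth positive function $u$ on $\R^3$, a smooth field $J$ with $\partial_tu=\dv J$, and continuous positive functions $e,r_1,r_2$ with $u^{\lambda_i}=e\,r_i^{p_i}$, such that the vectors
\begin{equation}\label{normalized}
\xi=(r_i\partial_i\log u)_{i=1,2},\qquad\eta=\Bigl(\frac{J_i}{e\,r_i}\Bigr)_{i=1,2}
\end{equation}
satisfy $|\xi|+|\eta|\le C$ and $\xi\cdot\eta\ge c>0$ on $\R^3$. Moreover, either $u(0,t)\to0$ as $t\to\infty$, or $u(0,t)\to\infty$ as $t\to-\infty$.
\end{Lemma}

\begin{proof}
Either $\max\lambda_i>1$ or $\min\lambda_i<1$. We may therefore label the variables so that
\[
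\mu=\lambda_2-1\qquad\text{and}\qquad\delta=(\lambda_2-\lambda_1)/p_1
\]
are nonzero and have the same sign $\iota\in\{-1,1\}$. Put $a=1/p_1$ and $b=1/p_2$.

\noindent\textbf{Step 1: A profile.} There are $Z\ge1$ and a smooth, even, positive function $g$ on $\R$ such that
\begin{gather}
g(z)=|z|^{b/a}\ \text{ for }|z|\ge2Z,\qquad\int_\R\bigl(g-|z|^{b/a}\bigr)\,dz=0,\label{g1}\\
zg'\ge0,\qquad|\delta|zg'+|\mu|(bg-azg')\ge cg.\label{g2}
\end{gather}
Indeed, let $0\le\chi\le1$ be smooth, zero near $0$ and equal to $1$ on $[1,\infty)$. Define $g_0$ by $zg_0'=\frac ba\chi(|z|)g_0$ and $g_0(\pm1)=1$. Then $g_0=|z|^{b/a}$ for $|z|\ge1$. It satisfies \eqref{g2}, since the left side of the second inequality equals $bg_0\bigl(|\delta|\chi/a+|\mu|(1-\chi)\bigr)$. Let $\psi$ be even, smooth and supported in $\{1<|z|<2\}$, with $\int\psi=\int(g_0-|z|^{b/a})$. Set $g=g_0-Z^{-1}\psi(z/Z)$. The perturbation and its image under $z\,d/dz$ are $O(1/Z)$, and they are supported where $g_0\ge1$ and $zg_0'\ge b/a$. Thus $g$ has all the properties for large $Z$.

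\noindent\textbf{Step 2: Auxiliary functions.} For $(y,\tau)\in\R^2$, put $\langle\tau\rangle=\sqrt{1+\tau^2}$, $z=y\langle\tau\rangle^{-a}$ and
\[
G=\langle\tau\rangle^bg(z),\qquad\varrho=G^{1/b},\qquad W=\int_0^yG\,dy',\qquad\Phi=\tau\varrho^{b-1},\qquad\mathcal D=\delta y\partial_y+\mu\tau\partial_\tau.
\]
Then $\varrho\approx\langle\tau\rangle+|y|^{1/a}$. Say that $f$ has order $m$ if $|\partial_y^i\partial_\tau^jf|\le C_{ij}\varrho^{m-ia-j}$ for all $i,j\ge0$. For $|z|\le2Z$ we have $\varrho\approx\langle\tau\rangle$, and elsewhere $G=|y|^{b/a}$. Hence $G$ has order $b$, and so does $\Phi$. The operator $\mathcal D$ preserves orders. By \eqref{g1}, $W$ is independent of $\tau$ where $|z|\ge2Z$. Since $W=\langle\tau\rangle^{a+b}\int_0^zg$, it follows that
\begin{equation}\label{W}
|W_\tau|\le C\varrho^{a+b-1}.
\end{equation}
We have
\[
yG_y=\langle\tau\rangle^bzg',\qquad\tau G_\tau=\tau^2\langle\tau\rangle^{b-2}(bg-azg').
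\]
The function $bg-azg'$ is bounded and $b<1$, so \eqref{g2} gives $\iota\mathcal DG\ge cG-C$. It also gives $\tau\varrho_\tau/\varrho=\tau G_\tau/(bG)\le1$, whence
\[
b\varrho^{b-1}\le\varrho^{b-1}\bigl(1-(1-b)\tau\varrho_\tau/\varrho\bigr)=\Phi_\tau\le C\varrho^{b-1}.
\]
Now define
\[
H=\iota G-c_0(\Phi+\mathcal D\Phi),\qquad\phi=c_0\Phi_\tau,\qquad V=-\iota W_\tau.
\]
Fixing first $c_0>0$ small and then $M$ large, we obtain
\begin{equation}\label{bounds}
\iota H\ge G/2,\qquad M+\mathcal DH\approx\varrho^b,\qquad|H_y|\le C\varrho^{b-a},\qquad\phi\approx\varrho^{b-1}.
\end{equation}
Since $\partial_\tau\mathcal D\Phi=\mathcal D\Phi_\tau+\mu\Phi_\tau$ and $1+\mu=\lambda_2$, we also have
\begin{equation}\label{hodo}
-H_\tau=V_y+\lambda_2\phi+\mathcal D\phi.
\end{equation}

\noindent\textbf{Step 3: The solution.} From now on $y=e^{\delta s}x_1$ and $\tau=e^{\mu s}t$. Let
\[
h(x_1,t,s)=Ms+H(y,\tau).
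\]
Then $h_s=M+\mathcal DH\ge c$. Therefore the equation $x_2=h(x_1,t,s)$ defines a smooth function $s(x,t)$ on $\R^3$. Put
\[
u=\exp s,\qquad J_1=u^{\lambda_2-\delta}\,\frac V{h_s},\qquad J_2=u^{\lambda_2}\phi+h_{x_1}J_1.
\]
We have $\partial_2s=1/h_s$, $\partial_1s=-h_{x_1}/h_s$ and $\partial_ts=-h_t/h_s$. With $(x_1,t,s)$ as independent variables in the middle expression, the chain rule gives
\[
h_s\dv J=\partial_{x_1}(h_sJ_1)+\partial_s(J_2-h_{x_1}J_1)=u^{\lambda_2}(V_y+\lambda_2\phi+\mathcal D\phi).
\]
On the other hand, $h_s\partial_tu=-u^{\lambda_2}H_\tau$. By \eqref{hodo}, $\partial_tu=\dv J$.

Take $e=u^{\lambda_2}/\varrho$, $r_1=u^{-\delta}\varrho^a$ and $r_2=\varrho^b$. Then $u^{\lambda_i}=e\,r_i^{p_i}$ and
\[
\xi_1=-\frac{\varrho^aH_y}{h_s},\quad\xi_2=\frac{\varrho^b}{h_s},\quad
\eta_1=\frac{\varrho^{1-a}V}{h_s},\quad\eta_2=\varrho^{1-b}\Bigl(\phi+\frac{H_yV}{h_s}\Bigr),\quad
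\xi\cdot\eta=\frac{\varrho\phi}{h_s}.
\]
The required bounds follow from \eqref{W} and \eqref{bounds}.

Finally, at $x=0$ we have
\[
M\iota s=-\iota H(0,\tau)\le-\tfrac12g(0)\langle u^\mu t\rangle^b.
\]
Thus $\iota s<0$, and $s$ cannot stay bounded along any sequence with $|t|\to\infty$. Hence $\iota s(0,t)\to-\infty$ as $|t|\to\infty$, which gives the last assertion.
\end{proof}

To pass to the diagonal equation \eqref{model} we use laminates. This way of producing measurable coefficients is familiar from linear elliptic equations, see Astala, Faraco and Sz\'ekelyhidi \cite{AFS}. For $U\subset\R^2\times\R^2$, let $U^{lc}$ be the set of points obtained from $U$ by finitely many convex combinations of two points whose difference $(\xi',\eta')$ satisfies $\xi'\cdot\eta'=0$. Let
\[
\mathcal O=\{(\xi,\eta):\xi_1\eta_1>0,\ \xi_2\eta_2>0\}.
\]

\begin{Lemma}\label{laminate}
Every compact subset of $\{\xi\cdot\eta>0\}$ is contained in $U^{lc}$ for some open $U\Subset\mathcal O$.
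\end{Lemma}

\begin{proof}
The hull of an open set is open, and $\mathcal O$ is an increasing union of open sets $U\Subset\mathcal O$. So it suffices to prove that $\xi\cdot\eta>0$ implies $(\xi,\eta)\in\mathcal O^{lc}$.

If $\xi_i=\eta_i=0$ for some $i$, we first split the point into the two points obtained by replacing $\xi_i$ with $\pm1$. Thus we may assume that $(\xi_i,\eta_i)\ne(0,0)$ for $i=1,2$. For large $A$, the vectors
\[
v=\frac{\eta-\xi/A}{A-1/A},\qquad w=\frac{A\xi-\eta}{A-1/A}
\]
have no zero component, and $(\xi,\eta)=(v,Av)+(w,w/A)$. For each $\theta\in(0,1)$, the point $(\xi,\eta)$ is therefore a convex combination of the points $(v,Av)/\theta$ and $(w,w/A)/(1-\theta)$ of $\mathcal O$. The scalar product associated with their difference is
\[
\Bigl(\frac v\theta-\frac w{1-\theta}\Bigr)\cdot\Bigl(\frac{Av}\theta-\frac w{A(1-\theta)}\Bigr).
\]
It is positive for small $\theta$. At $\theta=\frac12$ it tends to $-4\xi\cdot\eta<0$ as $A\to\infty$. Hence, for large $A$, it vanishes for some $\theta$.
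\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
\textbf{Unequal degrees.} A solution in two of the space variables is a solution in all of them, with the remaining components of the flux equal to zero. We may thus assume that $N=2$, and take $u$ from Lemma \ref{example}. Then
\[
E=e\sum_i|\xi_i|^{p_i}\approx e,\qquad J\cdot\nabla\log u=e\,\xi\cdot\eta\approx e,\qquad
|J_i|\le Ce\,r_i=Cu^{\lambda_i/p_i}e^{1-1/p_i}.
\]
Hence $u\in\cS(L)$, and (a) holds.

To prove (b), choose $U\Subset\mathcal O$ by Lemma \ref{laminate} so that $U^{lc}$ contains all values of $(\xi,\eta)$ on $\R^3$. Fix a compact set $U'\subset\mathcal O$ that contains a neighborhood of $\overline U$. For a point $P\in\R^3$ and a matrix $X\in\R^{2\times2}$, let
\[
\mathcal T_PX=(\xi',\eta')=\Bigl(\frac{r_1X_{11}}u,\frac{r_2X_{12}}u;\ \frac{X_{22}}{e\,r_1},-\frac{X_{21}}{e\,r_2}\Bigr),
\]
where $u,e,r_i$ are evaluated at $P$. This is a linear isomorphism, and $\xi'\cdot\eta'=\det X/(ue)$. Therefore, for every $\epsilon>0$, the lamination hull of the bounded open set
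\[
\mathcal M_P=\bigl\{(X,Y)\in\R^{2\times2}\times\R^2:(\xi,\eta)(P)+\mathcal T_PX\in U,\ |Y|<\epsilon\bigr\}
\]
contains $0$.

Divide a given cube $[-R,R]^3$ into cubes of side at most $\epsilon$. In each of them apply Theorem \ref{ci} to $\mathcal M_P$, with $P$ the center. Gluing the resulting maps gives a Lipschitz map $(v,\psi)$ with $|v|\le\epsilon$ and $|\partial_tv|\le\epsilon$. Its spatial gradient is bounded by a constant that depends on $R$ but not on $\epsilon$. Set
\[
\tilde u=u+v,\qquad\tilde J=J+\Bigl(\partial_2\psi+\int_0^{x_1}\partial_tv\,dx_1',\ -\partial_1\psi\Bigr).
\]
Then $\partial_t\tilde u=\dv\tilde J$ in distributions, and the integral term is at most $R\epsilon$ in absolute value.

Define $(\tilde\xi,\tilde\eta)$ by \eqref{normalized} with $\tilde u,\tilde J$ in place of $u,J$, keeping $e$ and $r_i$. By uniform continuity on $[-R,R]^3$, this pair differs from $(\xi,\eta)(P)+\mathcal T_P\nabla_x(v,\psi)\in U$ by a quantity which tends to zero in $L^\infty$ as $\epsilon\to0$. For small $\epsilon$ we thus have $u/2\le\tilde u\le2u$ and $(\tilde\xi,\tilde\eta)\in U'$ a.e. Consequently
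\[
a_i:=\frac{\tilde J_i}{|\partial_i\tilde u^{m_i}|^{p_i-2}\partial_i\tilde u^{m_i}}
=m_i^{1-p_i}\Bigl(\frac u{\tilde u}\Bigr)^{\lambda_i}\frac{\tilde\eta_i}{|\tilde\xi_i|^{p_i-2}\tilde\xi_i}
\]
lies in $[\Lambda^{-1},\Lambda]$, with $\Lambda$ independent of $R$ and $\epsilon$. The function $\tilde u$ solves \eqref{model} with these coefficients, and $|\tilde u-u|\le\epsilon$.

\noindent\textbf{Equal degrees with $(1-\lambda)\sigma\ge1$.} Here $\lambda<1$, and we use a solution of Barenblatt type. Define the $C^1$ function $\Pi\ge1$ on $\R^N$ by
\[
\Pi^{-1}+\sum_i|y_i|^{p_i'}\Pi^{1-p_i'}=1.
\]
Implicit differentiation shows that $\partial_i\Pi$ has the sign of $y_i$ and that $|\partial_i\log\Pi|^{p_i-1}\approx|y_i|/\Pi$. Let $\ell(t)$ be the maximal solution of $\ell'=\ell^{(1-\lambda)\sigma}$, $\ell(0)=1$. It is positive on an interval $(-\infty,T)$ with $T\le\infty$, and it tends to infinity as $t\to T$. Put
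\[
u=\ell^{-\sigma}\Pi(y)^{-1/(1-\lambda)},\qquad y_i=\ell^{-1/p_i}x_i,\qquad J_i=-\frac{\ell'}{p_i\ell}\,x_iu.
\]
Then $\partial_tu=\dv J$. Furthermore, $J_i$ has the sign of $\partial_iu$, and
\[
|\partial_iu^{m_i}|^{p_i-1}\approx u^\lambda\frac{|x_i|}{\ell\,\Pi}=\ell^{(1-\lambda)\sigma-1}|x_i|u\approx|J_i|.
\]
So $u$ itself solves an equation \eqref{model}. We have $u\le\ell^{-\sigma}$ and $|J_i|\le|x_i|\ell^{-\lambda\sigma-1}$. If $T<\infty$, we may therefore extend $u$ and $J$ by zero for $t\ge T$. Since $u(0,0)=1$ and $u(0,t)\to0$ as $t\to T$, both (a) and (b) hold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Theorem \ref{thm2} shows that (i) implies (ii), and (ii) clearly implies (iii). Assume that (i) fails, and let $u$ and $\Lambda$ be as in Theorem \ref{thm3}. Given $C$, choose $t_0<t_1$ with $u(0,t_0)>2Cu(0,t_1)$. Put $k=u(0,t_0)/2$ and $\tau=t_1-t_0$. On a cylinder containing $(0,t_0)+Q(k,C\tau)$ there is a continuous weak solution $\tilde u$ of \eqref{model}, with $\Lambda^{-1}\le a_i\le\Lambda$, so close to $u$ that $\tilde u(0,t_0)\ge k$ and $\tilde u(0,t_1)<k/C$. Thus \eqref{H} fails for every $C$, and (iii) is false.
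\end{proof}

\end{document}
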